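\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\xn}{|\!|\!|}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Blowup in the Keller--Segel model]{A necessary and sufficient condition\\ for blowup of radial solutions\\ in the minimal Keller--Segel model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the blowup time of radial solutions of the parabolic-elliptic Keller--Segel system in every dimension $d\ge2$ by a supremum of linear moments of the initial datum. This gives a critical norm which plays the role of the planar mass, and shows that the radial data of global solutions form a convex set. The results extend to fractional diffusion of order $\alpha\in(1,2)$.
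\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the maximal existence time $T_*$ of radially symmetric solutions of the Cauchy problem in $\R^d$, $d\ge2$,
\begin{align}
u_t-\Delta u+\nabla\cdot(u\nabla v)&=0,\label{equ}\\
\Delta v+u&=0,\label{eqv}\\
u(\cdot,0)&=u_0\ge0.\label{ini}
\end{align}
In biology, $u$ is the density of cells attracted by a chemical $v$ which they produce. In astrophysics, it is the density of a self-gravitating cloud with potential $v$. Infinite mass is allowed, so that data comparable with the Chandrasekhar steady state $u_C(x)=2(d-2)|x|^{-2}$, $d\ge3$, are included.

Biler and Zienkiewicz \cite[Theorem 2.2]{BZ} proved that a radial solution blows up not later than $T$ if
\begin{equation}\label{BZcond}
T\e^{T\Delta}u_0(0)>C(d),
\end{equation}
with the constant $C(d)\in[1,2]$ recalled in \eqref{Cd}. This constant is attained by an explicit selfsimilar solution from \cite{BCKSV}, but condition \eqref{BZcond} is not necessary for blowup. We replace it by one that is.

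Consider radial weights $\phi(x,t)$ which are convex functions of $|x|^d$, decay at infinity and vanish at $t=T$; the precise class is given in Section~2. Put
\begin{equation}\label{ellintro}
\begin{gathered}
\cC(\phi)=\frac12\int_0^T\!\!\int_{\R^d}\frac{|\nabla(\phi_t+\Delta\phi)|^2}{\phi_{rr}-\frac{d-1}{r}\phi_r}\dd x\dd t,\\
\ell_T(u_0)=\sup_{\cC(\phi)\le1}\int u_0\,\phi(\cdot,0)\dd x,\qquad \ell(u_0)=\sup_{T>0}\ell_T(u_0).
\end{gathered}
\end{equation}
These quantities are defined without reference to solutions of \eqref{equ}--\eqref{eqv}. We prove the following.
\begin{itemize}
\item A radial solution blows up not later than $T$ \emph{if and only if} $\ell_T(u_0)\ge1$ (Theorem \ref{main}). Condition \eqref{BZcond} corresponds to Gaussian weights.
\item The radial data with $T_*>T$, as well as those with $T_*=\infty$, form convex sets (Corollary \ref{convex}).
\item If $\ell(u_0)<1$, then there is a global solution with $\|u(t)\|_\infty\le C/t$, even if $u_0$ is a measure. If $\ell(u_0)>1$, there is no global solution (Theorem \ref{dich}). The quantity $\ell$ is equivalent to the Morrey norm in $M^{d/2}(\R^d)$, and for $d=2$ it is the mass divided by $8\pi$.
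\item For $d\ge10$ there is an explicit blowup criterion which, unlike \eqref{BZcond}, is exact at $u_C$ (Proposition \ref{ten}). The order $\sigma_d\sqrt d$ of the blowup threshold for the radial concentration found in \cite{BZ} is optimal (Proposition \ref{shell}).
\end{itemize}
In Section 3 the first three results are extended to the system
\begin{equation}\label{frac}
u_t+(-\Delta)^{\alpha/2}u+\nabla\cdot(u\nabla v)=0,\qquad \Delta v+u=0,\qquad 1<\alpha<2.
\end{equation}

That $\ell_T(u_0)>1$ implies blowup follows from the method of Fujita \cite{Fu}, as adapted in \cite{BZ}. The main point is the converse. Its model is the dual solvability condition of Baras and Pierre \cite{BP} for semilinear equations with a convex source; see also \cite{BCMR} for the regularity of solutions strictly below a threshold. The nonlinearity in \eqref{equ} is not a convex source. However, it becomes one after two integrations in $r$, and the diffusion still obeys a minimum principle at that level. This allows us to construct optimal weights from the solution itself, and to deduce from them a logarithmic gain over the scale invariant estimate.

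Radial symmetry is used throughout. It cannot simply be dropped from \eqref{BZcond}, see Remark \ref{nonrad}. We do not settle whether a large Morrey norm forces nonradial solutions in dimensions $d\ge3$ to blow up eventually.

\medskip\noindent{\bf Notation.}
We write $r=|x|$, and $\sigma_d$ is the area of the unit sphere. We put $A=(-\Delta)^{\alpha/2}$ and $\gamma=1-1/\alpha$, and $P_t$ is the kernel of $\e^{-tA}$. For a radial function or measure $g$ let
\[
M_g(r)=\int_{\{|y|<r\}}g,\qquad w_g=\frac{M_g}{\sigma_dr^d},\qquad b_g(x)=-x\,w_g(|x|),
\]
\[
Q_g(r)=\int_0^1w_g(\lambda r)\lambda^{2d-1}\dd\lambda .
\]
Thus $\nabla\cdot b_g=-g$, and $\nabla v=b_u$ by the Gauss theorem. Moreover,
\begin{equation}\label{rel}
\begin{gathered}
g=d\,w_g+r\partial_rw_g,\qquad w_g=r^{1-2d}\partial_r(r^{2d}Q_g),\\
fw_g+gw_f=r^{1-2d}\partial_r(r^{2d}w_fw_g).
\end{gathered}
\end{equation}
The radial concentration of $g\ge0$ is $\xn g\xn=\sup_{r>0}r^{\alpha-d}M_g(r)$; it is equivalent to the norm in $M^{d/\alpha}(\R^d)$, see \cite{BKZ}. For radial $\phi$ we set
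\[
K\phi=\phi_{rr}-\frac{d-1}{r}\phi_r=r^{d-1}(r^{1-d}\phi_r)_r .
\]

We denote by $X$ the set of nonnegative radial measures $u_0$ with bounded $b_{u_0}$, that is, with $M_{u_0}(r)\le Cr^{d-1}$. It contains the nonnegative radial functions in $L^\infty\cap M^{d/\alpha}$, and also the surface measures of spheres centered at the origin. Finally, $Y$ is the space of smooth functions, scalar or vector valued, which are $O((1+|x|)^{-d-\alpha})$ together with all their derivatives.

\section{Blowup time of radial solutions}

For $d=2$, a solution of finite mass blows up exactly when its mass exceeds $8\pi$. Biler, Karch and Pilarczyk \cite{BKP} asked whether some quantity plays the same role for $d\ge3$. They proved global existence for sufficiently regular radial data with $\xn u_0\xn<2\sigma_d$. On the other side, \eqref{BZcond} gives blowup when $\xn u_0\xn$ exceeds a number which is asymptotically at most $4\sigma_d\sqrt{\pi d}$, see \cite[Proposition 2.6]{BZ}. Naito \cite{N} obtained criteria in terms of steady states, and showed that the constant $2\sigma_d$ is optimal for $d\ge10$. Data lying below $u_C$ are studied in \cite{BKW,NS,W}. To our knowledge, no condition which is both necessary and sufficient for the blowup of general radial solutions was known for $d\ge3$.

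In this section $\alpha=2$ and $A=-\Delta$. We keep the letters $\alpha$ and $A$ in the arguments that will be used again in Section~3. We begin with two identities.

\begin{lemma}\label{ident}
Let $\phi$ be radial and vanish at infinity, with $\nabla\phi\in Y$. Let $f,g$ be bounded radial functions. Assume that $K\phi\ge0$, or that $b_f$ and $b_g$ are bounded. Then
\begin{gather}
\int g\phi=\int b_g\cdot\nabla\phi=\int Q_g\,|x|^2K\phi,\label{id1}\\
\int(fb_g+gb_f)\cdot\nabla\phi=\int b_f\cdot b_g\,K\phi.\label{id2}
\end{gather}
If $K\phi\ge0$, then $\phi_r\le0\le\phi$, and for every radial measure $u_0\ge0$
\begin{equation}\label{id3}
\int u_0\phi=\int b_{u_0}\cdot\nabla\phi=\int_0^\infty M_{u_0}|\phi_r|\dd r.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{rel}, the integrals $\int b_g\cdot\nabla\phi$ and $\int(fb_g+gb_f)\cdot\nabla\phi$ have the form $-\sigma_d\int_0^\infty(r^{2d}H)_r\,r^{1-d}\phi_r\dd r$, with $H=Q_g$ and $H=w_fw_g$ respectively. Integrate by parts. The boundary terms at infinity are $O(r^{1-\alpha})$. If $K\phi\ge0$, then $r^{1-d}\phi_r$ is nondecreasing with limit zero, which gives the signs. The remaining equalities follow from the Fubini theorem.
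\end{proof}

The proofs of our two theorems use only the following properties of the diffusion.

\begin{lemma}\label{diff}
\begin{itemize}
\item[(i)] $P_t(x)=t^{-d/\alpha}P_1(t^{-1/\alpha}x)$, where $P_1\in Y$ is a positive, radially decreasing probability density. The operator $A$ is continuous on $Y$.
\item[(ii)] $KP_1\ge0$, and $C_\alpha(d):=2\int|\nabla P_1|^2/KP_1\le d/(d-1)$.
\item[(iii)] Let $g$ be radial, with $b_g$ bounded together with all its derivatives. If $Q_g$ has a negative global minimum at $r_0\ge0$, then $Q_{Ag}(r_0)\le0$.
\item[(iv)] There is $\kappa=\kappa(d,\alpha)>0$ with the following property. Let $b=-\beta(r)x/r$, $\beta\ge0$, be bounded together with all its derivatives. If $|b|$ has a positive global maximum at $x_0$, then $b\cdot Ab\ge\kappa|x_0|^{-\alpha}|b|^2$ at $x_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is clear. Since $KP_1=\frac14(r^2+2(d-2))P_1$, we have
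\begin{equation}\label{Cd}
C_2(d)=2\int\frac{|x|^2P_1(x)}{|x|^2+2(d-2)}\dd x=C(d),
\end{equation}
which is the constant of \cite{BZ}. The Jensen inequality and $\int|x|^2P_1=2d$ give (ii).

For (iii), write $Q=Q_g$. We claim that
\begin{equation}\label{QDelta}
Q_{\Delta g}=Q_{rr}+\frac{d+3}{r}Q_r+\frac{4(d-1)(d-2)}{r^2}\int_0^1\big(Q(\lambda r)-Q(r)\big)\lambda^{2d-3}\dd\lambda .
\end{equation}
Both sides vanish for constant $Q$. For $Q=r^k$ with even $k\ge2$, both are equal to
\[
\frac{k(k+d)(k+2d)}{k+2d-2}\,r^{k-2}.
\]
The general case follows by approximating $Q$ by even polynomials on bounded intervals. At a global minimum $r_0>0$ each term in \eqref{QDelta} is nonnegative. If $r_0=0$, then $Q=Q(0)+ar^2+O(r^4)$ with $a\ge0$, and $Q_{\Delta g}(0)=2a(d+1)(d+2)/d\ge0$.

Finally, $b\cdot Ab=\beta\big(-\beta_{rr}-\frac{d-1}r\beta_r+\frac{d-1}{r^2}\beta\big)$, so (iv) holds with $\kappa=d-1$.
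\end{proof}

By (i), we have $\|\nabla^k\e^{-tA}f\|\le C_kt^{-k/\alpha}\|f\|$ for the supremum norm. On bounded time intervals the same holds for the norm $\sup(1+|x|)^{d+\alpha}|f|$.

For radial $u$ the system is equivalent to the equation
\begin{equation}\label{beq}
b_t+Ab=ub,\qquad u=-\nabla\cdot b,
\end{equation}
for $b=\nabla v$. By a solution we mean a solution of the Duhamel form of \eqref{beq} for which $\|b(t)\|_\infty+t^{1/\alpha}\|\nabla b(t)\|_\infty$ is locally bounded on $[0,T_*)$. As $1/\alpha<1$, the usual contraction argument in this norm gives the following standard facts.
\begin{itemize}
\item[(L1)] If $u_0\in X$ and $\|b_{u_0}\|_\infty\le B$, then there is a unique solution on $[0,cB^{-1/\gamma}]$, where $c=c(d,\alpha)$. It is radial and smooth for $t>0$, with $u\ge0$, $\|b(t)\|_\infty\le2B$ and $\|\nabla^kb(t)\|_\infty\le C_kBt^{-k/\alpha}$. It depends continuously on $b_{u_0}\in L^\infty$.
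\item[(L2)] Consequently, $T_*$ is lower semicontinuous with respect to $b_{u_0}\in L^\infty$. If $T_*<\infty$, then $\|b(t)\|_\infty\to\infty$ as $t\nearrow T_*$, and $\limsup_{t\nearrow T_*}\|u(t)\|_\infty=\infty$ by the Gronwall lemma.
\item[(L3)] If $u_0\in C_c^\infty$ and $s<T_*$, then all derivatives of $b$ are bounded on $\R^d\times[0,s]$, and $b\to0$ as $|x|\to\infty$ uniformly on $[0,s]$.
\end{itemize}

A \emph{weight} on $[t_0,T]$ is a function $\phi(x,t)$, radial in $x$ and vanishing as $|x|\to\infty$, such that $t\mapsto\nabla\phi(t)\in Y$ is continuous and piecewise $C^1$, and
\[
K\phi\ge0,\qquad \phi(T)=0 .
\]
Its \emph{cost} is
\begin{equation}\label{cost}
\cC(\phi)=\frac12\int_{t_0}^T\!\!\int\frac{|F_\phi|^2}{K\phi}\dd x\dd t,\qquad F_\phi=\nabla\phi_t-A\nabla\phi,
\end{equation}
where $0/0=0$ and $a/0=\infty$ for $a>0$. We define $\ell_T$ and $\ell$ as in \eqref{ellintro}, using the weights on $[0,T]$ and the cost \eqref{cost}. The cost is homogeneous of degree one, so $\int u_0\phi(0)\le\ell_T(u_0)\,\cC(\phi)$ whenever $0<\cC(\phi)<\infty$. Weights can be extended by zero, so $\ell_T$ is nondecreasing in $T$.

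\begin{theorem}\label{main}
Let $d\ge2$, $u_0\in X$ and $0<T<\infty$. The solution of \eqref{equ}--\eqref{ini} blows up not later than $T$ if and only if $\ell_T(u_0)\ge1$. In other words,
\[
T_*=\min\{T>0:\ \ell_T(u_0)\ge1\},\qquad \min\emptyset=\infty .
\]
\end{theorem}

By \eqref{beq}, \eqref{id1} and \eqref{id2}, the moment of a solution with respect to a weight satisfies
\begin{equation}\label{moment}
\frac{\rm d}{{\rm d}t}\int u\phi=\int b\cdot F_\phi+\frac12\int|b|^2K\phi\ \ge\ -\frac12\int\frac{|F_\phi|^2}{K\phi}.
\end{equation}
For the Gaussian weight this identity is the starting point of \cite{BZ}. Equality holds in \eqref{moment} when $F_\phi=-(K\phi)\,b$. We will show that weights with this property always exist. First we collect two elementary facts about the cost.

\begin{lemma}\label{elem}
{\rm(i)} Let $\phi$ be a weight on $[t_0,T]$ of finite cost, and let $g\in X$ or $g\equiv1$. Then
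\[
\int g\,\phi(t_0)\le\cC(\phi)\int_0^{T-t_0}\|\e^{-tA}g\|_\infty\dd t .
\]
In particular, $\int\phi(t)\dd x\le(T-t)\,\cC(\phi)$ for all $t\in[t_0,T]$.

{\rm(ii)} For $0<h<\tau$, the function $\chi(x,t)=(s+h-t)^2P_{\tau+s-t}(x)$ is a weight on $[s,s+h]$, and its cost is $C_\alpha(d)h$.
\end{lemma}

\begin{proof}
(i) Let $f(t)=\e^{-(t-t_0)A}g$, $Z=\int f\phi$ and $k(t)=\frac12\int|F_\phi|^2/K\phi$. Then $Z'=\int b_f\cdot F_\phi$. Since $b_f\cdot\nabla\phi\ge0$, Lemma \ref{ident} gives
\[
\int|b_f|^2K\phi=2\int fb_f\cdot\nabla\phi\le2\|f\|_\infty Z .
\]
By the Cauchy inequality, $|Z'|\le2(k\|f\|_\infty Z)^{1/2}$. As $Z(T)=0$, we get $Z(t_0)^{1/2}\le\int_{t_0}^T(k\|f\|_\infty)^{1/2}\dd t$. It remains to apply the Cauchy inequality in $t$.

(ii) We have $F_\chi=-2(s+h-t)\nabla P_{\tau+s-t}$, and the integral $\int|\nabla P_t|^2/KP_t$ does not depend on $t$.
\end{proof}

\begin{lemma}[Optimal weights]\label{adj}
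Let $u_0\in X\cap C_c^\infty$ and $0<s<T_*$. Let $\psi$ be radial and vanish at infinity, with $\nabla\psi\in Y$ and $K\psi\ge0$. Then there is a radial $\phi$ vanishing at infinity, with $\nabla\phi\in C^1([0,s];Y)$, such that
\[
F_\phi=-(K\phi)\,b,\qquad\phi(s)=\psi,\qquad K\phi\ge0\ \text{ on }[0,s].
\]
\end{lemma}

\begin{proof}
For radial fields $b$ and $\Psi=\nabla\phi$ we have $(K\phi)b=2(b\cdot\nabla)\Psi-(\nabla\cdot\Psi)b$. So we solve the backward linear system
\[
\Psi_t-A\Psi+2(b\cdot\nabla)\Psi-(\nabla\cdot\Psi)b=0,\qquad\Psi(s)=\nabla\psi .
\]
By (L3) and the weighted estimates of $\e^{-tA}$, iteration of the Duhamel formula gives a unique solution in $C^1([0,s];Y)$. By uniqueness it is a radial field. Hence it is the gradient of a radial $\phi$ vanishing at infinity.

We prove that $K\phi\ge0$ by duality. Fix $t_0\in[0,s)$ and $0\le q\in C_c^\infty((0,\infty))$. By \eqref{rel} there is a radial $g_0$ with $Q_{g_0}=q$ and $b_{g_0}\in C_c^\infty$. Solve the linearized equation
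\[
a_t+Aa=ua+gb,\qquad g=-\nabla\cdot a,\qquad a(t_0)=b_{g_0},
\]
on $[t_0,s]$. The field $a=b_g$ is radial and bounded together with all its derivatives. By \eqref{id2},
\[
\frac{\rm d}{{\rm d}t}\int a\cdot\nabla\phi=\int a\cdot F_\phi+\int a\cdot b\,K\phi=0 .
\]
Therefore \eqref{id1} gives
\begin{equation}\label{dual}
\int q\,|x|^2K\phi(t_0)=\int Q_{g(s)}|x|^2K\psi .
\end{equation}

By \eqref{rel}, the function $Q=Q_{g(t)}$ satisfies
\[
Q_t=-Q_{Ag}+w_uw_g=-Q_{Ag}+w_u(2dQ+rQ_r).
\]
Since $a$ is bounded, $Q=O(1/r)$ at infinity. Take $L>2d\sup w_u$. If $\e^{-Lt}Q$ took a negative value, it would attain a negative minimum over $[0,\infty)\times[t_0,s]$, at a time $t>t_0$. At that point $Q_t\le LQ$ and $rQ_r=0$. By Lemma \ref{diff}(iii) we would also have $Q_t\ge2dw_uQ>LQ$, a contradiction. Thus $Q\ge0$, and the right hand side of \eqref{dual} is nonnegative. As $q$ is arbitrary, $K\phi(t_0)\ge0$.
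\end{proof}

The next estimate is the core of the proof. The first term in the minimum is the scale invariant bound, and the second one is the logarithmic gain.

\begin{lemma}\label{key}
Let $u_0\in X\cap C_c^\infty$ and $\ell_T(u_0)\le\theta<1$. For $r>0$ and $0<s<\min\{T,T_*\}$ put $h=\min\{r^\alpha,T-s\}$. Then, with $C_0=C_0(d,\alpha)$,
\begin{equation}\label{keyest}
w_u(r,s)\le\frac{C_0}{h}\min\left\{1,\ \frac1{(1-\theta)\log(1+s/h)}\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau=r^\alpha$. By continuity it suffices to prove \eqref{keyest} for $0<h<\min\{\tau,T-s\}$. On $[s,s+h]$ let $\phi$ be the weight $\chi$ of Lemma \ref{elem}(ii). On $[0,s]$ let $\phi$ be given by Lemma \ref{adj} with $\psi=\chi(s)$. Then $\phi$ is a weight on $[0,s+h]$, and
\[
\cC(\phi)=I+C_\alpha(d)h,\qquad I=\frac12\int_0^s\!\!\int|b|^2K\phi<\infty .
\]
By \eqref{moment}, the moment $y(t)=\int u\phi$ satisfies
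\begin{equation}\label{yprime}
y'=-\frac12\int|b|^2K\phi\qquad\text{on }[0,s].
\end{equation}
Hence $y(s)+I=y(0)\le\theta\,(I+C_\alpha(d)h)$. It follows that
\begin{equation}\label{first}
y(s)\le C_\alpha(d)h,\qquad\cC(\phi)\le\frac{C_\alpha(d)h}{1-\theta}.
\end{equation}

Since $M_u$ is nondecreasing in $r$, we have $Q_u\le w_u/d$. Also, \eqref{id1} with $g\equiv1$ reads $\int|x|^2K\phi=2d^2\int\phi$. Using \eqref{id1}, the Cauchy inequality, \eqref{yprime} and Lemma \ref{elem}(i), we obtain on $[0,s]$
\[
y^2\le\Big(\frac1d\int|b|\,|x|\,K\phi\Big)^2\le2\int\phi\ \int|b|^2K\phi\le-4(s+h-t)\,\cC(\phi)\,y' .
\]
We may assume $y(s)>0$, so that $y>0$ on $[0,s]$. Integrating $(1/y)'$ over $[0,s]$ gives
\begin{equation}\label{second}
y(s)\le\frac{4\,\cC(\phi)}{\log(1+s/h)}.
\end{equation}

Finally, if $p_1$ is the value of $P_1$ on the unit sphere, then
\[
y(s)=h^2\int u(s)P_\tau\ge h^2p_1r^{-d}M_u(r,s)=h^2p_1\sigma_d\,w_u(r,s).
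\]
Now \eqref{keyest} follows from \eqref{first} and \eqref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $T_*>T$. By (L2), the solution with the datum $(1+\eps)u_0$ also exists beyond $T$ for some $\eps>0$. Integrating \eqref{moment} for this solution gives $(1+\eps)\int u_0\phi(0)\le\cC(\phi)$ for every weight on $[0,T]$. Thus $\ell_T(u_0)<1$.

Conversely, let $\ell_T(u_0)\le\theta<1$ and $\|b_{u_0}\|_\infty\le B_0$. We have to show that $T_*>T$.

\emph{Step 1: $u_0\in C_c^\infty$.} Put $B(t)=\|b(t)\|_\infty$. By (L3) this maximum is attained. Since $u=|b|_r+(d-1)w_u$, we have $u=(d-1)w_u$ at a maximum point of $|b|$. So \eqref{beq} and Lemma \ref{diff}(iv) give
\begin{equation}\label{maxb}
\partial_t|b|\le\big((d-1)w_u-\kappa r^{-\alpha}\big)|b|\qquad\text{at the maximum points of }|b(\cdot,t)| .
\end{equation}

Let $t_0=\min\{T/2,cB_0^{-1/\gamma}\}$, so that $B\le2B_0$ on $[0,t_0]$. Choose $h_0>0$ such that
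\[
\frac{(d-1)C_0}{(1-\theta)\log(1+t_0/h_0)}\le\min\{\kappa,\gamma/2\},
\]
and put $L=(d-1)C_0/h_0$. In \eqref{keyest} use the second bound if $h\le h_0$, and the first one otherwise. We get
\[
(d-1)w_u(r,s)\le\kappa r^{-\alpha}+\frac{\gamma}{2(T-s)}+L,\qquad t_0\le s<\min\{T,T_*\}.
\]
Together with \eqref{maxb} this yields
\[
B(s)\le2B_0\,\e^{LT}\Big(\frac{T}{T-s}\Big)^{\gamma/2}.
\]
Hence $T_*\ge T$ by (L2). Moreover, by (L1) the solution continues from time $s$ for a time at least $c'(T-s)^{1/2}$. This exceeds $2(T-s)$ when $T-s$ is small. Consequently, the solution exists on $[0,T+\delta]$ and satisfies $B(t)\le B_1$ there, where $\delta>0$ and $B_1$ depend only on $d,\alpha,\theta,T,B_0$.

\emph{Step 2: general data.} Take probability densities $\omega_n\in C_c^\infty((1,1+1/n))$, and define $u_{0,n}$ by
\begin{equation}\label{approx}
M_{u_{0,n}}(r)=\int\mathbf 1_{\{r/\lambda>1/n\}}\,M_{u_0}\big(\min\{r/\lambda,n\}\big)\,\omega_n(\lambda)\dd\lambda .
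\end{equation}
This function is smooth and nondecreasing, vanishes near $0$, and is constant for large $r$. Thus $0\le u_{0,n}\in C_c^\infty$. Moreover, $M_{u_{0,n}}\le M_{u_0}$ and $M_{u_{0,n}}\to M_{u_0}$ almost everywhere. In particular $\|b_{u_{0,n}}\|_\infty\le B_0$, and $\ell_T(u_{0,n})\le\theta$ by \eqref{id3}.

By Step 1, the corresponding fields $b_n$ are uniformly bounded on $\R^d\times[0,T+\delta]$. By the derivative bounds in (L1), a subsequence converges locally uniformly for $t>0$, together with its gradient. Dominated convergence in the Duhamel formula shows that the limit is a solution on $[0,T+\delta]$ with the datum $u_0$. By uniqueness, $T_*>T$.
\end{proof}

Each $\ell_T$ is a supremum of linear functionals. This gives at once the following.

\begin{corollary}\label{convex}
For $u_0,u_1\in X$ and $0\le\lambda\le1$,
\[
T_*\big((1-\lambda)u_0+\lambda u_1\big)\ge\min\{T_*(u_0),T_*(u_1)\}.
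\]
In particular, the data in $X$ whose solutions are global form a convex set.
\end{corollary}

We turn to the critical quantity $\ell$. If $u_0\ge0$ is an arbitrary radial Radon measure, a global solution with this datum means a function $u$ with two properties: $u(t_0+\cdot)$ is a global solution with a datum in $X$ for each $t_0>0$, and $u(t)\to u_0$ vaguely as $t\searrow0$.

\begin{theorem}\label{dich}
Let $d\ge2$, and let $u_0\ge0$ be a radial Radon measure.
\begin{itemize}
\item[(i)] If $\ell(u_0)<1$, then there is a global solution such that
\[
\xn u(t)\xn+t\|u(t)\|_\infty\le C,\qquad t>0,
\]
where $C$ depends only on $d$, $\alpha$ and $\ell(u_0)$. For $u_0\in X$ it is the unique solution given by {\rm(L1)}.
\item[(ii)] If $\ell(u_0)>1$, then there is no global radial solution.
\item[(iii)] If $u_0\in X$ and $\ell(u_0)=1$, then the solution blows up in a finite time if and only if the supremum $\sup_T\ell_T(u_0)$ is attained.
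\end{itemize}
\end{theorem}

\begin{proof}
Part (iii) is contained in Theorem \ref{main}. For (ii), a global solution satisfies $\int u(t_0)\phi(t_0)\le\cC(\phi)$ for every weight on $[0,T]$ and every $t_0\in(0,T)$, by \eqref{moment}. Since $\phi\ge0$, letting $t_0\searrow0$ gives $\ell(u_0)\le1$.

For (i), put $\theta=\ell(u_0)$, and let $u_n$ be the solutions with the data \eqref{approx}. They are global by Theorem \ref{main}. Letting $T\to\infty$ in Lemma \ref{key}, we get
\begin{equation}\label{glob}
r^\alpha w_{u_n}(r,t)\le C_0\min\left\{1,\frac1{(1-\theta)\log(1+tr^{-\alpha})}\right\}.
\end{equation}
In particular $\xn u_n(t)\xn\le\sigma_dC_0$ and $|b_n|\le C_0r^{1-\alpha}$.

We claim that $t^\gamma|b_n|<L$ for some $L=L(d,\alpha,\theta)$. Suppose that the value $L$ is first reached at $(r_0,t_1)$. Then $Lt_1^{-\gamma}\le C_0r_0^{1-\alpha}$, that is, $r_0^\alpha\le(C_0/L)^{1/\gamma}t_1$. If $L$ is large, \eqref{glob} gives $(d-1)w_{u_n}\le\frac\kappa2r_0^{-\alpha}$ at this point. Then \eqref{maxb} gives
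\[
\partial_t(t^\gamma|b_n|)\le\Big(\frac\gamma{t_1}-\frac{\kappa}{2r_0^\alpha}\Big)L<0,
\]
which is impossible. This proves the claim.

Now apply (L1) from the time $(1-\delta)t$, with $\delta=\delta(L)$ small. We obtain $\|\nabla^kb_n(t)\|_\infty\le C_kt^{-\gamma-k/\alpha}$, and in particular $\|u_n(t)\|_\infty\le C/t$. A subsequence therefore converges, for $t>0$, to a solution with the same bounds. For $\varphi\in C_c^\infty$ the bound on $\xn u_n(t)\xn$ gives
\[
\Big|\frac{\rm d}{{\rm d}t}\int u_n\varphi\Big|\le\int u_n|A\varphi|+\|b_n\|_\infty\int u_n|\nabla\varphi|\le C_\varphi(1+t^{-\gamma}).
\]
Since $\gamma<1$, the limit attains the datum $u_0$. For $u_0\in X$ it is identified as in Step 2 above.
\end{proof}

\begin{remark}
Suppose that $u_0\in X$ gives a global solution for which $t\|u(t)\|_\infty$ is unbounded as $t\to\infty$. Examples are the nonzero steady states and the solutions which blow up in infinite time. Then $\ell(u_0)=1$. Hence the solution with the datum $\lambda u_0$ blows up in a finite time for every $\lambda>1$, and it is $O(1/t)$ for every $\lambda<1$.
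\end{remark}

In general we have no closed formula for $\ell_T$, but it admits explicit bounds. The rest of this section concerns only $\alpha=2$.

\begin{proposition}\label{bounds}
For $u_0\in X$,
\begin{equation}\label{twosided}
\frac{T\e^{T\Delta}u_0(0)}{C(d)}\le\ell_T(u_0)\le\int_0^T\|\e^{t\Delta}u_0\|_\infty\dd t .
\end{equation}
For every radial measure $u_0\ge0$,
\[
\ell(u_0)=\frac1{8\pi}\int u_0\quad\text{if }d=2,\qquad c(d)\xn u_0\xn\le\ell(u_0)\le\frac{\xn u_0\xn}{2\sigma_d}\quad\text{if }d\ge3,
\]
with some $c(d)>0$.
\end{proposition}

\begin{proof}
The upper bound in \eqref{twosided} is Lemma \ref{elem}(i). The lower bound holds for every radial measure $u_0\ge0$: take $s=0$, $\tau=T$ and $h\nearrow T$ in Lemma \ref{elem}(ii). It implies $\ell(u_0)\ge c(d)\xn u_0\xn$. For $d=2$ it implies $8\pi\ell(u_0)\ge\int u_0$, by letting $T\to\infty$ and using $C(2)=2$.

For $d=2$ the steady states $8a(1+a|x|^2)^{-2}$ converge to $8\pi\delta_0$ as $a\to\infty$. So \eqref{moment} gives $8\pi\phi(0,0)\le\cC(\phi)$, and it remains to note that $\phi(x,0)\le\phi(0,0)$.

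For $d\ge3$ let $b_C=-2x/|x|^2$ be the field of $u_C$. Integration by parts gives
\[
\int b_C\cdot\Delta\nabla\phi=4(d-2)\sigma_d\int_0^\infty\phi_rr^{d-4}\dd r=-\frac12\int|b_C|^2K\phi .
\]
Thus \eqref{moment} holds for $u_C$, and $\ell(u_C)\le1$. Since $M_{u_C}=2\sigma_dr^{d-2}$, the upper bound follows from \eqref{id3}.
\end{proof}

The first inequality in \eqref{twosided} shows that Theorem \ref{main} contains criterion \eqref{BZcond}, including the case of equality. The second one gives an analogue of the existence condition of Weissler \cite{We} for the semilinear heat equation. The bound by $\xn u_0\xn/(2\sigma_d)$ recovers global existence below the threshold of \cite{BKP}.

For $d\ge10$, the equation $F_\phi=-(K\phi)b_C$ has explicit solutions with $K\phi>0$. They lead to the following criterion.

\begin{proposition}\label{ten}
Let $d\ge10$, and let $p$ be either root of $p^2-(d-2)p+2(d-2)=0$. If $u_0\in X$ and
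\begin{equation}\label{tencond}
\int_0^\infty\big(M_{u_0}(r)-2\sigma_dr^{d-2}\big)\,r^{1-p}\,\e^{-r^2/4T}\dd r\ge0,
\end{equation}
then the solution blows up not later than $T$.
\end{proposition}

\begin{proof}
Both roots are real and lie in $(0,d-2)$. Let $\tau=T-t$ and
\[
\nabla\phi=-x\eta,\qquad\eta=r^{-p}\tau^{p-d/2}\e^{-r^2/4\tau}.
\]
Then $\eta_t+\eta_{rr}+\frac{d-1}r\eta_r+\frac{2(d-2)}{r^2}\eta=0$. Therefore
\[
K\phi=(d-2)\eta-r\eta_r>0,\qquad F_\phi=-x\Big(\eta_t+\eta_{rr}+\frac{d+1}r\eta_r\Big)=-(K\phi)\,b_C .
\]
Suppose that $T_*>T$, and put
\[
D(t)=\int(b-b_C)\cdot\nabla\phi=\int_0^\infty\big(M_u-2\sigma_dr^{d-2}\big)\,r\eta\dd r .
\]
The identity in \eqref{moment} holds with this $\phi$ for both $u$ and $u_C$, because the boundary terms on $\{|x|=\eps\}$ are $O(\eps^{d-2-p})$. Subtracting the two identities gives
\[
D'(t)=\frac12\int|b-b_C|^2K\phi>0,\qquad0<t<T .
\]
Since $u$ is bounded near $t=T$, we have $D(t)=O(\tau^{p/2})\to0$ as $t\nearrow T$. Hence $D(0)<0$, contrary to \eqref{tencond}.
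\end{proof}

\begin{remark}
For every $\lambda>1$, condition \eqref{tencond} holds for $u_0=\lambda u_C\mathbf 1_{\{1<|x|<R^2\}}$ and $T=R^2$, if $R$ is large. These data satisfy $\sup_tt\e^{t\Delta}u_0(0)\le\lambda$, while $C(d)>1$ by \cite[Proposition 7.1]{BKW}. So \eqref{BZcond} misses them when $\lambda\le C(d)$. For $\lambda<1$ the same data give global solutions, so the coefficient $2\sigma_d$ in \eqref{tencond} cannot be lowered. This also recovers the optimality of $2\sigma_d$ for $d\ge10$ proved in \cite{N}.
\end{remark}

Following \cite{BZ}, let $\cN$ be the infimum of those $N$ for which the solution with $M_{u_0}=N\mathbf 1_{(1,\infty)}$ blows up. By scaling and \eqref{id3}, every $u_0\in X$ with $\xn u_0\xn>\cN$ leads to blowup, and $\cN$ is the least number with this property.

\begin{proposition}\label{shell}
We have
\[
\frac14\le\liminf_{d\to\infty}\frac{\cN}{\sigma_d\sqrt d}\le\limsup_{d\to\infty}\frac{\cN}{\sigma_d\sqrt d}\le2\sqrt\pi .
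\]
\end{proposition}

\begin{proof}
Let $S$ be the surface measure of the unit sphere. By Theorem \ref{main}, $\cN=\sigma_d/\ell(S)$. The upper bound is the computation from \cite{BZ}, combined with $C(d)\le d/(d-1)$. Indeed, by the Stirling formula,
\[
\sup_{t>0}t\e^{t\Delta}S(0)=\sigma_d\sup_{t>0}t(4\pi t)^{-d/2}\e^{-1/4t}=\frac{1+o(1)}{2\sqrt{\pi d}},
\]
and we apply the first inequality in \eqref{twosided}.

For the lower bound, note that $\e^{t\Delta}S$ attains its maximum in $\{|x|\le1\}$. Let $Z$ be a standard Gaussian vector in $\R^d$. By the divergence theorem,
\begin{align*}
\e^{t\Delta}S(x)&=\int_{\{|y|<1\}}\nabla_y\cdot\big(yP_t(x-y)\big)\dd y\\
&=\mathbb E\Big[\Big(d-|Z|^2-\frac{x\cdot Z}{\sqrt{2t}}\Big)\mathbf 1_{\{|x+\sqrt{2t}Z|<1\}}\Big].
\end{align*}
The first factor has second moment $2d+|x|^2/(2t)$. The volume of the unit ball is at most $(2\pi\e/d)^{d/2}$, so the event has probability at most $(\e/(2td))^{d/2}$. Apply the Cauchy inequality and \eqref{twosided}, and substitute $s=2td$:
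\[
\sqrt d\,\ell(S)\le\frac12\int_0^\infty\Big(2+\frac1s\Big)^{1/2}\min\big\{1,(\e/s)^{d/4}\big\}\dd s .
\]
As $d\to\infty$, the right hand side tends to
\[
\frac12\int_0^{\e}\Big(2+\frac1s\Big)^{1/2}\dd s\le\frac{\e}{\sqrt2}+\sqrt{\e}<4 .\qedhere
\]
\end{proof}

Thus the gap of order $\sqrt d$ between the conditions on $\xn u_0\xn$ in \cite{BKP} and \cite{BZ} cannot be removed.

\begin{remark}\label{nonrad}
Without symmetry, no constant in \eqref{BZcond} guarantees blowup by time $T$. Indeed, by \eqref{id3} and Lemma \ref{elem}(i),
\[
\int u_0\phi(0)\le d\,\|w_{u_0}\|_\infty\int\phi(0)\le dT\|w_{u_0}\|_\infty\,\cC(\phi).
\]
For $u_0=N\mathbf 1_{\{R<|x|<R+1\}}$ we have $w_{u_0}\le N/R$, so $T_*>T$ when $R>dTN$. On the other hand, for $|x_0|=R\to\infty$ the quantity $T\e^{T\Delta}u_0(x_0)$ tends to $N$ times a positive number depending only on $T$. It remains to take $N$ large and to translate $x_0$ to the origin.
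\end{remark}

\section{The system with fractional diffusion}

For system \eqref{frac}, global existence for data lying below a singular steady state is proved in \cite{BKZ}. The sufficient condition $T\e^{-TA}u_0(0)>C_\alpha(d)$ for the blowup of radial solutions is \cite[Theorem 3.2]{BZ}, where the constant is the one in Lemma \ref{diff}(ii). That condition holds for all $\alpha\in(0,2)$. We need $\alpha>1$, both for the local theory and for the integrability of the weights, and we make no claim for $\alpha\le1$.

\begin{theorem}\label{fracthm}
Let $d\ge2$ and $1<\alpha<2$. Define $\ell_T$ and $\ell$ by means of the cost \eqref{cost} with $A=(-\Delta)^{\alpha/2}$. Then the solution of \eqref{frac} with a datum $u_0\in X$ blows up not later than $T$ if and only if $\ell_T(u_0)\ge1$. Corollary \ref{convex} and Theorem \ref{dich} hold for \eqref{frac} as well, and
\[
\frac{T\e^{-TA}u_0(0)}{C_\alpha(d)}\le\ell_T(u_0)\le\int_0^T\|\e^{-tA}u_0\|_\infty\dd t,\qquad C_\alpha(d)\le\frac d{d-1}.
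\]
\end{theorem}

We recall three classical formulas. With constants $c_1,c_2>0$ and a probability measure $\nu$ on $(0,\infty)$,
\begin{gather}
Af(x)=c_1\,{\rm p.v.}\!\int\frac{f(x)-f(y)}{|x-y|^{d+\alpha}}\dd y,\label{sing}\\
Af=c_2\int_0^\infty\big(f-\e^{\lambda\Delta}f\big)\lambda^{-1-\alpha/2}\dd\lambda,\label{bal}\\
P_1=\int_0^\infty G_\lambda\dd\nu(\lambda),\label{sub}
\end{gather}
where $G_\lambda$ is the heat kernel. Moreover, the derivatives of $P_1$ of order $k$ are $O((1+|x|)^{-d-\alpha-k})$; see, for instance, \cite[Section 3]{BZ}.

\begin{proof}
The corresponding arguments in Section 2 use only the inequality $\alpha>1$ and Lemma \ref{diff}. So it suffices to prove that lemma for $1<\alpha<2$.

(i) The properties of $P_1$ follow from \eqref{sub} and the decay just recalled. To see that $A$ is continuous on $Y$, split the integral \eqref{sing} at $|x-y|=1$. The inner part is controlled by second derivatives. The outer part is controlled because the convolution of $(1+|x|)^{-d-\alpha}$ with itself is $O((1+|x|)^{-d-\alpha})$.

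(ii) By \eqref{sub}, $KP_1=\int KG_\lambda\dd\nu(\lambda)\ge0$. The Cauchy inequality gives
\[
\frac{|\nabla P_1|^2}{KP_1}\le\int_0^\infty\frac{|\nabla G_\lambda|^2}{KG_\lambda}\dd\nu(\lambda).
\]
Integrating in $x$, we get $C_\alpha(d)\le C(d)\le d/(d-1)$.

(iii) The function $q(r,\lambda)=Q_{\e^{\lambda\Delta}g}(r)$ is $O(1/r)$ at infinity. By Lemma \ref{diff}(iii) for the Laplacian, $q_\lambda\ge0$ at every negative global minimum of $q(\cdot,\lambda)$. The minimum principle, applied to $q+\eps\lambda$ with $\eps\searrow0$, gives $q\ge\min Q_g=Q_g(r_0)$. Hence, by \eqref{bal},
\[
Q_{Ag}(r_0)=c_2\int_0^\infty\big(Q_g(r_0)-q(r_0,\lambda)\big)\lambda^{-1-\alpha/2}\dd\lambda\le0 .
\]

(iv) We have $b(x_0)\cdot(b(x_0)-b(y))\ge0$ for all $y$. On the half-space $\{y\cdot x_0<0\}$ this expression is at least $|b(x_0)|^2$, because $b(x_0)\cdot b(y)\le0$ there. Thus \eqref{sing} gives
\[
b(x_0)\cdot Ab(x_0)\ge c_1|b(x_0)|^2\int_{\{y\cdot x_0<0\}}\frac{{\rm d}y}{|x_0-y|^{d+\alpha}}=\kappa|x_0|^{-\alpha}|b(x_0)|^2 .\qedhere
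\]
\end{proof}

\end{document}
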